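\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\re}{\mathrm{Re}\,}

\begin{document}
\title[The number variance of zeta zeros at short range]{On the number variance of zeta zeros at short range\\ and the proportion of simple zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{abstract}
Assuming the Riemann hypothesis, we show that the number variance of zeta zeros in very short intervals, their mean multiplicity, and the long averages of Montgomery's function $F(\alpha)$ each exceed the conjectured value by a factor of at most $1.292$. The best constant obtained from pair correlation is $1.3208$. It follows that more than $70.8\%$ of the zeros are simple and more than $85.4\%$ are distinct. The first figure improves the proportion $19/27$ of Conrey, Ghosh and Gonek (1998) and Bui and Heath-Brown (2013). The proof joins the pair correlation method to the mollifier method, through an asymptotic formula for the correlation between $\zeta'(\rho)$ and the zeros near $\rho$.
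\end{abstract}

\maketitle

\section{Introduction}
The zeros of the Riemann zeta-function are expected to repel one another. We assume the Riemann hypothesis (RH) throughout and write the non-trivial zeros as $\rho=\frac12+i\gamma$. Sums over zeros respect multiplicity. The number of ordinates in $(0,t]$ is
\begin{equation}\label{eq:N}
N(t)=\frac{t}{2\pi}\log\frac{t}{2\pi e}+\frac78+S(t)+O\Big(\frac1t\Big),\qquad S(t)=\frac1\pi\arg\zeta(\tfrac12+it),
\end{equation}
and the number variance at $\delta$ mean spacings is
\[
V(\delta,T)=\frac1T\int_0^T\Big[S\Big(t+\frac{2\pi\delta}{\log T}\Big)-S(t)\Big]^2\d t.
\]
Berry \cite{Be} conjectured an asymptotic formula for $V(\delta,T)$. It was deduced from Montgomery's pair correlation conjecture in the universal regime by Gallagher and Mueller \cite{GaMu} and Fujii \cite{Fu}, and from a conjecture of Chan in the non-universal regime by Lugar, Milinovich and Quesada-Herrera \cite{LMQ}. Here we ask what can be proved from RH alone at the shortest scales. For small fixed $\delta$, Berry's formula states that
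\begin{equation}\label{eq:berry}
\lim_{T\to\infty}V(\delta,T)=\delta-\delta^2+O(\delta^4).
\end{equation}

We do not prove \eqref{eq:berry}. We narrow the known range for the coefficient of $\delta$, using information about the zeros that is not contained in Montgomery's theorem on pair correlation.

\subsection{Close pairs of zeros}
Let $n_\delta(\gamma)$ be the number of ordinates $\gamma'$ with $|\gamma-\gamma'|\le 2\pi\delta/\log T$, including $\gamma$ itself. Conjecturally, the mean of $n_\delta(\gamma)$ tends to $1$ as $T\to\infty$ and then $\delta\to0$.

\begin{theorem}\label{thm:main}
Assume RH. There is a constant $\delta_0>0$ such that, for all sufficiently large $T$,
\[
\sum_{0<\gamma\le T}n_{\delta_0}(\gamma)\le 1.2919\,N(T).
\]
\end{theorem}

Let $m_\rho$ be the multiplicity of $\rho$ and put $N^*(T)=\sum_{0<\gamma\le T}m_\rho$. Let $N_s(T)$ and $N_d(T)$ count the simple and the distinct zeros up to height $T$. Two methods have been used to bound these quantities on RH.

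The first is pair correlation. Montgomery \cite{Mo} showed that $\limsup N^*(T)/N(T)\le 4/3$. This was lowered to $1.3275$ by Montgomery and Taylor \cite{Mo2} and slightly further by Cheer and Goldston \cite{CG}. Chirre, Gon\c{c}alves and de Laat \cite{CGL} reached $1.3208$ by semidefinite programming, and $1.3155$ under the generalized Riemann hypothesis.

The second is the mollification of $\zeta'(\rho)$. Conrey, Ghosh and Gonek \cite{CGG} used it to show that at least $19/27=0.7037\ldots$ of the zeros are simple. They also assumed the generalized Lindel\"of hypothesis, which Bui and Heath-Brown \cite{BHB} later removed. This method cannot tell a double zero from a zero of higher order, so it gives no bound for $N^*(T)$. The conclusions of the two methods have been combined to count distinct zeros \cite{CGG}, and the resulting proportion on RH is $0.8477$ \cite{CGL}.

\begin{corollary}\label{cor:simple}
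Assume RH. For all sufficiently large $T$,
\[
N^*(T)\le1.2919\,N(T),\qquad N_s(T)\ge 0.7081\,N(T),\qquad N_d(T)\ge 0.854\,N(T).
\]
\end{corollary}

{\sc Remark}. Alp\"oge and Furman \cite{AF} recently obtained the Montgomery--Taylor proportion of simple zeros without RH; see also Lamzouri \cite{La}. Our argument uses RH in an essential way.

\subsection{Number variance and Montgomery's function}
Our bound toward \eqref{eq:berry} is the following.

\begin{theorem}\label{thm:variance}
Assume RH and fix $0<\delta\le\delta_0$. Then, as $T\to\infty$,
\[
\delta-\delta^2+o(1)\le V(\delta,T)\le 1.2919\,\delta-\delta^2+o(1).
\]
\end{theorem}

In the formulae of \cite{Fu,LMQ} for longer intervals, the zeros enter through the values for $\alpha>1$ of
\[
F(\alpha)=\Big(\frac{T}{2\pi}\log T\Big)^{-1}\sum_{0<\gamma,\gamma'\le T}T^{i\alpha(\gamma-\gamma')}\frac{4}{4+(\gamma-\gamma')^2}
\]
and of its shifted analogues. Montgomery conjectured that $F(\alpha)\sim1$ in this range. On RH, Carneiro, Milinovich and Ramos \cite{CMR} proved that the average of $F$ over a sufficiently long interval lies between $0.9303$ and $1.3208$.

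\begin{theorem}\label{thm:F}
Assume RH. There are constants $\ell_0$ and $T_0$ such that, for all $\ell\ge\ell_0$, $T\ge T_0$ and $\alpha_0\in\R$,
\[
\frac1\ell\int_{\alpha_0}^{\alpha_0+\ell}F(\alpha)\d\alpha<1.292.
\]
\end{theorem}

\subsection{A mixed discrete moment}\label{sec:mixed}
From now on $L=\log T$, the letters $p$ and $r$ denote primes, and
\[
\langle f\rangle=\frac1{N(T)}\sum_{0<\gamma\le T}f(\gamma),\qquad \|f\|=\langle|f|^2\rangle^{1/2}.
\]
We call a real function $a$ on $[0,\infty)$ \emph{admissible} if it is piecewise linear, with finitely many pieces and possibly with jumps, and is supported in $[0,\lambda]$ for some $\lambda<1$. For such $a$, let
\begin{equation}\label{eq:H}
H_a(t)=-\frac1L\sum_p\frac{\log p}{p^{1/2+it}}\,a\Big(\frac{\log p}{L}\Big).
\end{equation}
Fix $0<\theta<\frac12$. Let $P$ be a real polynomial on $[0,\theta]$ with $P(\theta)=0$, extended by zero to $(\theta,\infty)$. Define
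\begin{equation}\label{eq:U}
M(s)=\sum_{m\ge1}\frac{\mu(m)}{m^s}P\Big(\frac{\log m}{L}\Big),\qquad U(t)=\frac1L\,\zeta'(\tfrac12+it)M(\tfrac12+it).
\end{equation}

\begin{theorem}\label{thm:mixed}
Assume RH. For fixed $a$, $\theta$ and $P$ as above,
\[
\big\langle U\,\overline{H_a}\big\rangle=\int_0^1a(\alpha)E(\alpha)\d\alpha+O\Big(\frac1L\Big),
\]
where
\begin{equation}\label{eq:E}
E(\alpha)=P(0)\Big(\alpha-\frac{1-\alpha^2}{2}\Big)-(1-\alpha)\int_0^\infty P(u)\d u+\frac{P(\alpha)}2+\int_\alpha^\infty P(u)\d u.
\end{equation}
\end{theorem}

The mean of $\zeta'(\rho)$ against two Dirichlet polynomials shorter than $T^{1/2}$ was evaluated by Ng \cite{Ng}. Our proof uses the same method, which comes from \cite{CGG,BHB}. The point of Theorem \ref{thm:mixed} is that $H_a$ may have length $T^{1-\varepsilon}$, the whole of Montgomery's range, while the mollifier keeps its full length.

We now describe the proof of Theorem \ref{thm:main}. By the explicit formula, $\re H_a(\gamma)$ can be made large whenever $\gamma$ has a close neighbor. At most such zeros $U(\gamma)$ is small. Hence $|c+H_a-U|^2$ detects close pairs for a suitable constant $c$. We may choose $U$ to cancel much of $H_a$ at the other zeros, and Theorem \ref{thm:mixed} measures this cancellation. There is a further gain because only the real part of $H_a$ is needed. For primes below $T^{1/2}$ the mean square of the real part can be computed, and it is half that of the modulus. This last step is a use of triple correlation, first studied by Hejhal \cite{He}.

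Implied constants may depend on the fixed functions and parameters, but not on $\delta$. The letter $C$ denotes a positive constant that may change from line to line.

\section{A representation formula for local counts of zeros}
\subsection{Some auxiliary functions}
Let $\widehat K(\alpha)=\int_\R K(x)e^{-2\pi i\alpha x}\d x$. We use the non-negative kernel
\begin{equation}\label{eq:K}
K(x)=\Big(\frac{6\sin\pi x+\sin(\pi x/2)}{10\pi x}\Big)^2.
\end{equation}
The expression in parentheses is the Fourier transform of $\frac1{10}(6\cdot\mathbf 1_{[-1/2,1/2]}+\mathbf 1_{[-1/4,1/4]})$. Thus, for $\alpha\ge0$,
\begin{equation}\label{eq:Khat}
100\,\widehat K(\alpha)=36(1-\alpha)_++12(\tfrac34-\alpha)_++(\tfrac12-\alpha)_+-12(\tfrac14-\alpha)_+.
\end{equation}
We have $K(0)=0.4225$ and $\widehat K(0)=0.425$, and $K$ is positive on $[-\frac12,\frac12]$. Since $K(0)>\sqrt2-1$,
\begin{equation}\label{eq:sqrt}
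1+K(0)(n-2)\ge\sqrt{n-1}\qquad\text{for all integers }n\ge2.
\end{equation}
For $0<\lambda\le1$ and $\alpha\ge0$, put
\[
k_\lambda(\alpha)=\frac2\lambda\widehat K\Big(\frac\alpha\lambda\Big),\qquad c_\lambda=1+\frac{\widehat K(0)}{\lambda}-2K(0).
\]

\subsection{Representation formula}
\begin{lemma}\label{lem:rep}
Assume RH and fix $0<\lambda<1$. Uniformly for $T/L^2\le t\le T$,
\[
\sum_{\gamma'}K\Big(\lambda(t-\gamma')\frac L{2\pi}\Big)=\frac{\widehat K(0)}\lambda+\re H_{k_\lambda}(t)+O\Big(\frac{\log L}{L}\Big).
\]
\end{lemma}
\begin{proof}
We apply the Guinand--Weil explicit formula. Since $K(z)\ll e^{2\pi|\mathrm{Im}\,z|}/(1+|z|^2)$, the pole of $\zeta(s)$ contributes $O(T^{1/2}t^{-2})$. By Stirling's formula, the sum therefore equals
\[
\frac{\widehat K(0)}{\lambda}\frac{\log t}{L}-\frac1L\re\sum_n\frac{\Lambda(n)}{n^{1/2+it}}k_\lambda\Big(\frac{\log n}L\Big)+O\Big(\frac1L\Big).
\]
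Cubes and higher powers of primes contribute $O(1/L)$. On RH we have $\sum_{p\le x}p^{-2it}\log p\ll x^{1/2}L^2$ for $x\le T$ and $t$ in our range. Using this for $p>L^4$ and the trivial bound for $p\le L^4$, we see that the squares of primes contribute $O(\log L/L)$.
\end{proof}

\begin{lemma}\label{lem:detect}
Assume RH and fix $0<\lambda<1$. Let $0<\delta\le\frac12$, and let $T$ be large in terms of $\delta$. If $T/L^2\le\gamma\le T$ and $n_\delta(\gamma)\ge2$, then
\[
c_\lambda+\re H_{k_\lambda}(\gamma)\ge\big(1-O(\delta^2)\big)\sqrt{n_\delta(\gamma)-1}.
\]
\end{lemma}
\begin{proof}
Write $n=n_\delta(\gamma)$. We have $K\ge0$ everywhere, and $K(x)=K(0)+O(\delta^2)$ for $|x|\le\delta$. By Lemma \ref{lem:rep}, the left-hand side is positive and is at least $1+K(0)(n-2)-O(\delta^2n)$. Since $1+K(0)(n-2)\gg n$, the result follows from \eqref{eq:sqrt}.
\end{proof}

\section{Contributions from the primes and from the mollifier}
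\subsection{Mean values of $H_a$}
\begin{lemma}\label{lem:H}
Assume RH and let $a$ be admissible. As $T\to\infty$,
\[
\langle H_a\rangle=\int_0^1\alpha\,a(\alpha)\d\alpha+o(1),\qquad \|H_a\|^2=\int_0^1\alpha\,a(\alpha)^2\d\alpha+o(1).
\]
If $a$ is supported in $[0,\lambda]$ with $\lambda<\frac12$, then also
\[
\|\re H_a\|^2=\frac12\int_0^1\alpha\,a(\alpha)^2\d\alpha+o(1).
\]
\end{lemma}
\begin{proof}
Gonek's uniform version of Landau's formula \cite{Go2} states that, for $x>1$,
\begin{equation}\label{eq:landau}
\sum_{0<\gamma\le T}x^\rho=-\frac T{2\pi}\Lambda(x)+O\Big(x\log(2xT)\log\log3x+\frac{x\log x}{D(x)}+\frac{\log 2T}{\log x}\Big).
\end{equation}
Here $D(x)$ is the distance from $x$ to the nearest prime power other than $x$, and $\Lambda(x)=0$ unless $x$ is a prime power. For integers $2\le n\le T$ it gives
\[
\sum_{0<\gamma\le T}n^{-\rho}=-\frac T{2\pi}\frac{\Lambda(n)}n+O(L^2).
\]
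Taking $n=p$ and using Mertens' theorem, we obtain the formula for $\langle H_a\rangle$. Taking $n=pp'$, we obtain $\langle H_a^2\rangle=o(1)$ when $\lambda<\frac12$.

In $\|H_a\|^2$, the terms $p=p'$ give the stated integral. For $p'<p\le T^\lambda$ we write $p^{\rho-1}(p')^{-\rho}=p^{-1}(p/p')^\rho$ and use \eqref{eq:landau}, whose main term vanishes. These terms contribute to $\sum_\gamma|H_a(\gamma)|^2$ an amount
\[
\ll L^2\sum_{p'<p\le T^\lambda}\Big(\frac1{p'\operatorname{dist}(p/p',\mathbb Z)}+\frac1{p-p'}\Big)\ll T^\lambda L^4.
\]
The last assertion follows from $2(\re H_a)^2=|H_a|^2+\re (H_a^2)$.
\end{proof}

Lemmas \ref{lem:rep} and \ref{lem:H}, together with the bound $n_{1/2}(\gamma)\ll L$ for $\gamma<T/L^2$, show that
\begin{equation}\label{eq:second}
\langle n_{1/2}^2\rangle\ll1.
\end{equation}

\subsection{Mean values of $U$}
The next lemma is the mean value theorem of Conrey, Ghosh and Gonek \cite{CGG}, proved without the generalized Lindel\"of hypothesis by Bui and Heath-Brown \cite{BHB}. Their polynomial is $P(\theta(1-x))/P(0)$ in our notation.

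\begin{lemma}\label{lem:U}
Assume RH. Suppose that $P(0)\ne0$, and put $I=\int_0^\theta P(u)\d u$. As $T\to\infty$,
\[
\langle U\rangle=\frac{P(0)}2+I+o(1),\qquad
\|U\|^2=\frac{P(0)^2}3+P(0)I+I^2+\frac1{12}\int_0^\theta P'(u)^2\d u+o(1).
\]
\end{lemma}

The function $U$ vanishes at a multiple zero. We need to know that it is also small at most zeros that have a close neighbor.

\begin{lemma}\label{lem:bad}
Assume RH and let $0<\delta\le\frac12$. Let $\mathcal B$ be the set of ordinates in $(0,T]$ with $n_\delta(\gamma)\ge2$ and $|U(\gamma)|>\delta^{1/2}$. Then
\[
\sum_{\gamma\in\mathcal B}n_\delta(\gamma)\ll\delta^{1/4}N(T).
\]
\end{lemma}
\begin{proof}
Put $\Phi(t)=\zeta(\frac12-\frac1L+it)M(\frac12+it)$. The mollified second moment in Levinson's method \cite[Theorem 2]{Co} gives
\[
\int_1^T\big|\zeta^{(j)}(\tfrac12-\tfrac1L+it)M(\tfrac12+it)\big|^2\d t\ll TL^{2j}\qquad(j=0,1)
\]
for every polynomial $P$ vanishing at $\theta$. Since $M'/L$ is the mollifier attached to $-uP(u)$, it follows that
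\begin{equation}\label{eq:Phi}
\int_1^T\big(|\Phi(t)|^2+L^{-2}|\Phi'(t)|^2\big)\d t\ll T.
\end{equation}

Let $\gamma\in\mathcal B$, so that $\rho$ is simple. On RH, the Hadamard product for Riemann's $\xi$-function gives
\[
\frac{|\xi'(\rho)|}{|\xi(\rho-1/L)|}=L\prod_{\gamma'\ne\gamma}\frac{|\gamma-\gamma'|}{\sqrt{L^{-2}+(\gamma-\gamma')^2}}\le2\pi\delta L,
\]
where we have kept only the factor from a neighbor within $2\pi\delta/L$. By Stirling's formula, $U(\gamma)\ll\delta|\Phi(\gamma)|$. Hence $|\Phi(\gamma)|\gg\delta^{-1/2}$.

Divide $[1,T]$ into intervals $J$ with lengths between $1/L$ and $2/L$, and let $n_J$ be the number of ordinates in $J$. By \eqref{eq:Phi} and Sobolev's inequality, $\sum_J\sup_J|\Phi|^2\ll N(T)$. Thus $O(\delta N(T))$ of these intervals meet $\mathcal B$. Also $\sum_Jn_J^2\ll N(T)$ by \eqref{eq:second}. The Cauchy--Schwarz inequality gives $\#\mathcal B\ll\delta^{1/2}N(T)$. A second application, again with \eqref{eq:second}, completes the proof.
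\end{proof}

\section{The mixed moment}\label{sec:proofmixed}
In this section we prove Theorem \ref{thm:mixed}. Let $a$ be supported in $[0,\lambda]$ with $\lambda<1$. We write $e(x)=e^{2\pi ix}$ and
\[
y=T^\theta,\qquad z=T^\lambda,\qquad \beta_m=\mu(m)P\Big(\frac{\log m}L\Big),\qquad a_p=\frac{\log p}L\,a\Big(\frac{\log p}L\Big),\qquad A(s)=\sum_p\frac{a_p}{p^s}.
\]
The coefficients $\beta_m$ and $a_p$ are bounded, and they vanish for $m>y$ and $p>z$. Choose $T'=T+O(1)$ at distance $\gg1/L$ from every ordinate, and put $X=T'/2\pi$. Let
\[
g_0=1,\qquad g_1=-\log,\qquad g_2=\Lambda*\log,
\]
so that $g_j$ gives the coefficients of $\zeta\cdot(\zeta'/\zeta)^j$. For squarefree $q$, the normalized Ramanujan sum is
\[
\varrho_q(n)=\prod_{r\mid q,\ r\nmid n}\frac{-1}{r-1}.
\]

\subsection{Auxiliary lemmas}
The first lemma follows the large sieve argument of \cite{BHB}.

\begin{lemma}\label{lem:sieve}
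Let $f(n)=\sum_{pk=n}a_p\,g_2(k)$. Then
\[
\sum_{m\le y}\frac{\mu^2(m)}m\bigg|\sum_{n\le mX}f(n)\big(e(-n/m)-\varrho_m(n)\big)\bigg|\ll T.
\]
\end{lemma}
\begin{proof}
Let $d=(m,n)$ and $n=d\nu$. We expand $e(-n/m)$ in Dirichlet characters to the modulus $m/d$, evaluated at $\nu$. The principal character gives $\varrho_m(n)$. Every other character is induced by a primitive character $\psi$ modulo $q>1$, where $m=dhq$, and its Gauss sum has modulus at most $q^{1/2}$. The sum in the lemma is therefore
\begin{equation}\label{eq:reduce}
\ll L\sum_{dh\le y}\frac{\mu^2(dh)}{dh^2}\sum_{Q}Q^{-3/2}\,\mathcal E,\qquad
\mathcal E=\sum_{Q<q\le2Q}\ \sideset{}{^*}\sum_{\psi\bmod q}\ \max_{u\le Y}\bigg|\sum_{\substack{\nu\le u\\(\nu,h)=1}}f(d\nu)\psi(\nu)\bigg|.
\end{equation}
Here $Q$ runs over the powers of two in $[1,y/(dh)]$, and $Y=2hQX$. It suffices to prove that, for every fixed $B$,
\begin{equation}\label{eq:target}
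\mathcal E\ll\tau(dh)^CQ^{1/2}YL^{-B},
\end{equation}
where $\tau$ is the divisor function and $C$ does not depend on $B$.

Fix $\eta>0$ with $\lambda<1-2\eta$ and $\theta<\frac12-2\eta$. Put $W=T^{1/2}$ and $Y_0=Y/(QT^{\eta})$, so that $Y_0\gg T^{1-\eta}$. Vaughan's identity
\[
\Lambda=\Lambda_{\le W}+\mu_{\le W}*\log-\mu_{\le W}*\Lambda_{\le W}*1+\mu_{>W}*\Lambda_{>W}*1
\]
expresses $f$ through four convolutions $f_1*\dots*f_J$ with $J\le5$. Call $f_i$ \emph{smooth} if it is $1$ or $\log$. In a factorization of $d\nu\le dY$, a variable attached to a non-smooth $f_i$ is at most $\max(z,W,dY/W)$. This is less than $Y_0$, because $dQ\le y$.

We assign each prime factor of $d$ to the first variable that it divides. Then $(f_1*\dots*f_J)(d\nu)$ becomes the sum, over $d_1\cdots d_J=d$, of the convolutions of the sequences
\[
\nu_i\longmapsto f_i(d_i\nu_i)\,\mathbf 1_{(\nu_i,\,d_{i+1}\cdots d_J)=1}.
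\]
We attach the condition $(\nu_i,h)=1$ to each sequence and split into ranges $Y_i\le\nu_i<2Y_i$ with $\prod Y_i\le Y$. It remains to prove \eqref{eq:target} for each such box. Let $B'$ be large in terms of $B$.

\smallskip
\emph{Case 1: $Q\le L^{B'}$.} If $\prod Y_i\le Y^{1/2}$, the trivial bound is enough. Otherwise some $Y_i$ is at least $Y^{1/10}$. We sum over that variable by the Siegel--Walfisz theorem for the primes or for $\mu$, or by the P\'olya--Vinogradov inequality if it is smooth. The coprimality conditions cost a factor $\tau(dh)$. This saves an arbitrary power of $L$, and we sum over the other variables trivially.

\smallskip
\emph{Case 2: some $Y_i>Y_0$.} This variable is smooth. By the P\'olya--Vinogradov inequality, the box contributes
\[
\ll\tau(dh)L^C\,Q^{5/2}\,Y/Y_0=\tau(dh)L^CQ^{7/2}T^\eta\ll\tau(dh)L^CQ^{1/2}Y\,T^{2\theta+\eta-1}.
\]

\smallskip
\emph{Case 3: $Q>L^{B'}$ and every $Y_i\le Y_0$.} We claim that the $Y_i$ can be divided into two groups, each with product at most $Y_0$. This is clear if $\prod Y_i\le Y_0$. Otherwise some subproduct lies in $[Y_0^{1/2},Y_0]$. The complementary product is then at most $Y/Y_0^{1/2}$, which is at most $Y_0$ because $Y/Y_0=QT^\eta\le Y_0^{1/2}$. The bilinear form of the large sieve, with a maximum over the cutoff \cite[Chapter 28]{Da}, now bounds the contribution of the box by
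\[
L^CY^{1/2}\big(Q^2+QY_0^{1/2}+Y^{1/2}\big)=L^CQ^{1/2}Y\big(Q^{3/2}Y^{-1/2}+T^{-\eta/2}+Q^{-1/2}\big).
\]
Since $Q^3/Y\ll T^{2\theta-1}$, this proves \eqref{eq:target}.
\end{proof}

\begin{lemma}\label{lem:ram}
Assume RH. Let $q$ be squarefree, $x\ge\max(q,2)$ and $\varepsilon>0$. Then
\[
\sum_{k\le x}g_2(k)\varrho_q(k)=xR_q(x)+O\big((x/q)^{1/2}x^\varepsilon\big),
\]
where $R_q(x)=0$ if $q$ has three or more prime factors, and
\[
R_1(x)=\tfrac12\log^2x+O(\log x),\quad R_r(x)=\frac{\log r}{r-1}\big(\log x-\tfrac32\log r+O(1)\big),\quad R_{rr'}(x)=-\frac{\log r\log r'}{(r-1)(r'-1)}.
\]
\end{lemma}
\begin{proof}
Comparing Euler factors, we have
\[
Z_q(s):=\sum_{k\ge1}\frac{\varrho_q(k)}{k^s}=\zeta(s)\prod_{r\mid q}\frac{r^{1-s}-1}{r-1}.
\]
For $j\ge1$, the value $\varrho_q(r^jk)$ equals $\varrho_q(k)$ if $r\nmid q$, and $\varrho_{q/r}(k)$ if $r\mid q$. Hence
\begin{equation}\label{eq:gen}
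\sum_{k\ge1}\frac{g_2(k)\varrho_q(k)}{k^s}=Z_q'(s)\bigg(\frac{\zeta'}{\zeta}(s)+\sum_{r\mid q}\frac{\log r}{r^s-1}\bigg)-\sum_{r\mid q}\frac{\log r}{r^s-1}Z'_{q/r}(s).
\end{equation}
On RH, this is $\ll q^{-1/2}(q(2+|s|))^\varepsilon$ for $\re s\ge\frac12+\varepsilon$, away from $s=1$. Perron's formula, truncated at height $x$, gives the lemma, with $xR_q(x)$ equal to the residue at $s=1$ of \eqref{eq:gen} multiplied by $x^s/s$.

For $q=1$, the series is $\zeta'(s)^2/\zeta(s)=(s-1)^{-3}+\cdots$. For $q>1$, the function $Z_q$ is entire, so the first term in \eqref{eq:gen} contributes $-xZ_q'(1)$. We have
\[
Z_r'(1)=\frac{\frac12\log^2r+O(\log r)}{r-1},\qquad Z_{rr'}'(1)=\frac{\log r\log r'}{(r-1)(r'-1)},
\]
and $Z_q'(1)=0$ if $q$ has more than two prime factors. The second term in \eqref{eq:gen} has a pole only when $q=r$. It then contributes $x\frac{\log r}{r-1}(\log x-\log r+O(1))$.
\end{proof}

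\subsection{Reduction to exponential sums}
Since $\overline{H_a(\gamma)}=-A(1-\rho)$, we have
\begin{equation}\label{eq:S}
\big\langle U\overline{H_a}\big\rangle=-\frac{\mathcal S}{L\,N(T)},\qquad \mathcal S=\sum_{0<\gamma\le T}\zeta'(\rho)M(\rho)A(1-\rho).
\end{equation}

\begin{lemma}\label{lem:contour}
Assume RH. Then $-\overline{\mathcal S}=\Sigma_0+2\Sigma_1+\Sigma_2+O(T)$, where
\[
\Sigma_j=\sum_{p\le z}a_p\sum_{m\le y}\frac{\beta_m}m\sum_{k\le mX/p}g_j(k)\Big(\log\frac{kp}m\Big)^{2-j}e\Big(-\frac{kp}m\Big).
\]
\end{lemma}
\begin{proof}
Replacing the condition $\gamma\le T$ by $\gamma\le T'$ changes $\mathcal S$ by $O((yz)^{1/2}T^\varepsilon)$. Let $\kappa=1+1/L$. We integrate
\[
\frac{\zeta'(s)^2}{\zeta(s)}M(s)A(1-s)
\]
around the rectangle with vertices $\kappa+i$, $\kappa+iT'$, $1-\kappa+iT'$ and $1-\kappa+i$. The residues give $\mathcal S$. By the convexity bound for $\zeta'$ and the bound $\zeta'/\zeta\ll L^2$, the horizontal sides contribute $O((yT^{1/2}+z)T^\varepsilon)$.

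On the right side we integrate termwise. There are no diagonal terms, because $g_2(1)=g_2(p)=0$ and so $(g_2*\beta)(p)=0$. The other terms contribute
\[
\ll\sum_{p\le z}\sum_{n\ne p}\frac{|(g_2*\beta)(n)|}{n^\kappa|\log(n/p)|}\ll zT^\varepsilon.
\]

Write the functional equation as $\zeta(1-s)=\chi(1-s)\zeta(s)$. For $s=\kappa+it$ it gives
\[
\frac{\zeta'}{\zeta}(1-s)=-\frac{\zeta'}{\zeta}(s)-\log\frac t{2\pi}+O\Big(\frac1t\Big).
\]
Taking the complex conjugate of the integral over the left side, we find that
\[
-\overline{\mathcal S}=\frac1{2\pi i}\int_{\kappa+i}^{\kappa+iT'}\chi(1-s)\,\zeta(s)\Big(\log\frac t{2\pi}+\frac{\zeta'}{\zeta}(s)\Big)^2A(s)M(1-s)\d s+O(T).
\]
We now use Gonek's stationary phase lemma \cite{Go1}, in the form applied in \cite{CGG}. If $w(n)\ll(\tau(n)\log2n)^C$, then uniformly for $1\le v\le T'$,
\[
\frac1{2\pi i}\int_{\kappa+i}^{\kappa+iv}\chi(1-s)\sum_{n\ge1}\frac{w(n)}{n^s}M(1-s)\d s=\sum_{m\le y}\frac{\beta_m}m\sum_{n\le mv/2\pi}w(n)e(-n/m)+O(yT^{1/2+\varepsilon}).
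\]
We expand the square and apply this to each term. Integration by parts in $v$ replaces each factor $\log(t/2\pi)$ by $\log(n/m)$. Since $\theta<\frac12$ and $\lambda<1$, every error term is $O(T)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mixed}}
In $\Sigma_0$ and $\Sigma_1$, the sum over $k$ is $\ll L^2/\operatorname{dist}(p/m,\mathbb Z)$ unless $m\in\{1,p\}$. All other values of $m$ therefore contribute $O((y+z)L^4)$.

In $\Sigma_2$, Lemma \ref{lem:sieve} lets us replace $e(-kp/m)$ by $\varrho_m(kp)$. This equals $\varrho_q(k)$, where $q=m/(m,p)$. We apply Lemma \ref{lem:ram} with $x=mX/p$. Its error terms contribute $O(T^{1/2+\varepsilon}z^{1/2})$ in all.

Fix $p$ and put $\alpha=\log p/L$. Every remaining term carries the factor $x\beta_m/m=X\beta_m/p$. We evaluate the sums over $r$ and over $r<r'$ by Mertens' theorem. The table lists the contributions to $\Sigma_0+2\Sigma_1+\Sigma_2$ as multiples of $a_pXL^2/p$, each with an error $O(1/L)$. The primes $r$ and $r'$ differ from $p$, and the integrals are over $u\ge0$.
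\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|l}
m&\text{contribution}\\ \hline
1&P(0)\big(1-2(1-\alpha)+\tfrac12(1-\alpha)^2\big)\\
r&-\int P(u)\big(1-\alpha-\tfrac u2\big)\d u\\
rr'&-\tfrac12\int uP(u)\d u\\
p&-P(\alpha)\big(1-2+\tfrac12\big)\\
pr&\int P(\alpha+u)\big(1-\tfrac u2\big)\d u\\
prr'&\tfrac12\int uP(\alpha+u)\d u
\end{array}
\]
These six quantities add up to $E(\alpha)$. By Lemma \ref{lem:contour} and Mertens' theorem,
\[
-\overline{\mathcal S}=XL^2\sum_p\frac{a_p}pE\Big(\frac{\log p}L\Big)+O(TL)=XL^2\int_0^1a(\alpha)E(\alpha)\d\alpha+O(TL).
\]
Since $N(T)=XL+O(T)$, the theorem follows from \eqref{eq:S}.\qed

\section{Proofs of main theorems}
\subsection{Proof of Theorem \ref{thm:main}}
Let $P_1(u)=(\frac12-u)(1.04+1.8u)$ on $[0,\frac12]$. Fix $0<\lambda<1$, and choose
\[
\theta=\frac\lambda2,\qquad P(u)=P_1\Big(\frac u\lambda\Big),\qquad b=0.18\cdot\mathbf 1_{[0,\lambda/2]},\qquad a=k_\lambda-b.
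\]
Let $\delta>0$ be small and fixed, and let $T$ be large. Suppose that $T/L^2\le\gamma\le T$, that $n_\delta(\gamma)\ge2$, and that $\gamma\notin\mathcal B$. Then $|U(\gamma)|\le\delta^{1/2}$, and Lemma \ref{lem:detect} gives
\[
\big(1-O(\delta^{1/2})\big)\sqrt{n_\delta(\gamma)-1}\le|c_\lambda+H_a(\gamma)-U(\gamma)|+|\re H_b(\gamma)|.
\]
This also holds trivially when $n_\delta(\gamma)=1$. The ordinates below $T/L^2$ contribute $O(T)$ to $\sum n_\delta(\gamma)$, and those in $\mathcal B$ are covered by Lemma \ref{lem:bad}. By Minkowski's inequality,
\begin{equation}\label{eq:key}
\langle n_\delta-1\rangle\le\big(\|c_\lambda+H_a-U\|+\|\re H_b\|\big)^2+O(\delta^{1/4})+o(1).
\end{equation}
We expand
\begin{equation}\label{eq:expand}
\|c_\lambda+H_a-U\|^2=c_\lambda^2+2c_\lambda\re\langle H_a\rangle+\|H_a\|^2-2c_\lambda\re\langle U\rangle-2\re\big\langle U\overline{H_a}\big\rangle+\|U\|^2.
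\end{equation}
By Lemma \ref{lem:H}, Lemma \ref{lem:U} and Theorem \ref{thm:mixed}, both norms in \eqref{eq:key} have limits as $T\to\infty$. The formulae for these limits are continuous in $\lambda$ up to $\lambda=1$, and we evaluate them there.

At $\lambda=1$ we have $c_1=0.58$. The limit of $\|\re H_b\|^2$ is $0.18^2/16=0.045^2$. For the mollifier,
\[
P_1(0)=0.52,\qquad\int_0^{1/2}P_1(u)\d u=0.1675,\qquad\int_0^{1/2}P_1'(u)^2\d u=0.6758.
\]
The limits of $\langle U\rangle$ and $\|U\|^2$ are therefore exactly $0.4275$ and $0.26160625$. By \eqref{eq:E},
\[
E(\alpha)=\begin{cases}0.0975\,\alpha-0.57\,\alpha^2+0.6\,\alpha^3,&0\le\alpha\le\frac12,\\ -0.4275+0.6875\,\alpha+0.26\,\alpha^2,&\frac12\le\alpha\le1.\end{cases}
\]
By \eqref{eq:Khat}, the function $a$ is linear on each quarter of $[0,1]$. The integrals over these quarters are as follows, to seven decimal places.
\[
\renewcommand{\arraystretch}{1.3}
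\begin{array}{c|c|r|r|r}
\text{interval}&a(\alpha)&\int\alpha a&\int\alpha a^2&\int aE\\ \hline
(0,\frac14)&0.67-0.74\alpha&0.0170833&0.0093983&0.0003943\\
(\frac14,\frac12)&0.73-0.98\alpha&0.0327083&0.0118632&-0.0009428\\
(\frac12,\frac34)&0.90-0.96\alpha&0.0456250&0.0140625&0.0066172\\
(\frac34,1)&0.72-0.72\alpha&0.0187500&0.0021938&0.0073547
\end{array}
\]
The exact totals are $\frac{137}{1200}$, $\frac{36017}{960000}$ and $\frac{8591}{640000}$. The limiting value of \eqref{eq:expand} is thus
\[
0.58^2+1.16\cdot\frac{137}{1200}+\frac{36017}{960000}-1.16\cdot0.4275-2\cdot\frac{8591}{640000}+0.26160625=\frac{117701}{480000}<0.4952^2.
\]
Finally, $(0.4952+0.045)^2<0.29182$. We take $\lambda$ close enough to $1$, and then $\delta=\delta_0$ small enough. For all large $T$, \eqref{eq:key} gives $\langle n_{\delta_0}\rangle\le1.2919$.\qed

\subsection{Proof of Corollary \ref{cor:simple}}
The first inequality follows from $m_\rho\le n_{\delta_0}(\gamma)$. Every positive integer $m$ satisfies $\mathbf 1_{m=1}\ge2-m$ and $1/m\ge(3-m)/2$. Summing these over the zeros, we obtain
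\[
N_s(T)\ge2N(T)-N^*(T),\qquad N_d(T)\ge\tfrac12\big(3N(T)-N^*(T)\big),
\]
which give the other two inequalities.\qed

\subsection{Proof of Theorem \ref{thm:variance}}
Let $h=2\pi\delta/L$. By \eqref{eq:N}, the functions $S(t+h)-S(t)$ and $N(t+h)-N(t)-\delta$ differ by $o(1)$ in mean square on $[0,T]$. We have
\begin{align*}
\int_0^T\big(N(t+h)-N(t)\big)\d t&=hN(T)+O(1),\\
\int_0^T\big(N(t+h)-N(t)\big)^2\d t&=\sum_{0<\gamma,\gamma'\le T}\big(h-|\gamma-\gamma'|\big)_++O(L).
\end{align*}
The double sum lies between $hN(T)$ and $hN(T)\langle n_{\delta_0}\rangle$. Since $hN(T)\sim\delta T$, the result follows from Theorem \ref{thm:main}.\qed

\subsection{Proof of Theorem \ref{thm:F}}
Let $G$ be the Beurling--Selberg majorant of the indicator function of $[\alpha_0,\alpha_0+\ell]$ with $\widehat G$ supported in $[-\delta_0,\delta_0]$; see \cite{Va}. Since $G\ge0$, we have $|\widehat G|\le\widehat G(0)=\ell+1/\delta_0$. The function $F$ is non-negative, and $N(T)\le TL/2\pi$ for large $T$. Hence
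\[
\int_{\alpha_0}^{\alpha_0+\ell}F(\alpha)\d\alpha\le\int_\R F(\alpha)G(\alpha)\d\alpha\le\frac{2\pi}{TL}\sum_{0<\gamma,\gamma'\le T}\Big|\widehat G\Big((\gamma'-\gamma)\frac L{2\pi}\Big)\Big|\le1.2919\Big(\ell+\frac1{\delta_0}\Big).
\]
This is less than $1.292\,\ell$ once $\ell$ is large.\qed

\end{document}
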